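\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\renewcommand{\bold}[1]{\medskip \noindent {\bf #1 }\nopagebreak}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Ann}{Ann}

\begin{document}

\title[Cylinder heights in rank at least 3]{Heights of cylinders in orbit closures of rank at least 3}
\author{Claude}
\date{Autonomous unpublished manuscript}

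\begin{abstract}
We prove that in an orbit closure of translation surfaces that has rank at least 3 and no rel, equivalent cylinders have the same height up to a factor of 2. In the minimal stratum $\cH(2g-2)$ their heights are equal.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and results}
The simplest $GL(2,\bR)$ orbit closures of translation surfaces are the full loci of covers of strata of Abelian or quadratic differentials. All others are expected to be rare. Within a fixed genus this is confirmed by finiteness theorems, such as those of Lanneau-Nguyen-Wright \cite{LNW} and Eskin-Filip-Wright \cite{EFW}, but these leave room for new examples as the genus grows. Mirzakhani conjectured that every orbit closure of higher rank is a locus of covers. There are counterexamples of rank 2 \cite{MMW, EMMW}, and the conjecture is open in rank at least 3 \cite[Remark 1.3]{AWdiamonds}.

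In a full locus of covers without rel, an equivalence class of cylinders is the preimage of a single cylinder, and this determines their heights. We show that in rank at least 3 the heights always behave in this way.

\begin{thm}\label{T:main}
Let $\cM$ be an orbit closure of rank at least 3 with no rel. Then the ratio of the heights of any two $\cM$-parallel cylinders is $1$, $2$ or $\frac12$.
\end{thm}

There is no assumption on the genus or on the orders of the zeros. Every orbit closure in $\cH(2g-2)$ has no rel, and there the factor 2 disappears.

\begin{thm}\label{T:minimal}
If $\cM\subset\cH(2g-2)$ has rank at least 3, then $\cM$-parallel cylinders have equal heights.
\end{thm}

\begin{cor}
Suppose a surface in $\cH(2g-2)$ has $k$ parallel cylinders with distinct heights. Then the rank of its orbit closure is at most 2 or at least $k$.
\end{cor}

The corollary holds because, without rel, the number of equivalence classes in one direction is at most the rank. If $k\geq \frac g2+1$, the second alternative makes the orbit closure a component of the stratum or a locus of double covers \cite{AWhigh}.

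Theorem \ref{T:main} is sharp. The factor 2 occurs for covers of quadratic differentials that are singular over only some preimages of the poles. Irrational ratios occur in rank 2 \cite{EMMW}, and with rel the ratios need not be constant. The theorem implies that $\cM$ is defined over $\bQ$, a property that by itself would allow any rational ratio. It falls short of Mirzakhani's conjecture, since we do not construct the covering maps.

\subsection{Terminology}
Let $T\subset H^1(X,\Sigma;\bR)$ be the real tangent space of $\cM$ at $X=(X,\omega)$, where $\Sigma$ is the set of zeros and marked points. Let $p$ be the projection to absolute cohomology. The \emph{rank} of $\cM$ is $\frac12\dim p(T)$, and $\cM$ has \emph{no rel} if $p$ is injective on $T$. By the \emph{period} of a relative cycle we mean the linear functional that it defines on $T$. Cylinders are \emph{$\cM$-parallel}, or \emph{equivalent}, if their core curves have proportional periods.

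An \emph{edge} is a horizontal saddle connection, and a \emph{vertex} is a component of the union of the edges. A horizontal cylinder has two \emph{ends}, its top and bottom circles, and each lies on a vertex. Two cylinders are \emph{adjacent} if they lie on the two sides of an edge.

\begin{defn}
Let $\cC$ be an equivalence class, rotated to be horizontal. A vertex is \emph{sealed} if it has a neighborhood inside the closure of $\cC$, and the periods of its edges are proportional to those of the core curves. A cylinder of $\cC$ is a \emph{half cylinder} if it has a sealed end, and is \emph{full} otherwise. The \emph{size} of a cylinder is its height if it is full, and twice its height if it is a half cylinder.
\end{defn}

A sealed vertex stays sealed under every deformation along which $\cC$ persists. We will show that equivalent cylinders have equal sizes.

\subsection{Outline of proof}
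Theorems \ref{T:main} and \ref{T:minimal} follow from a statement about the boundary of an orbit closure of rank exactly 3.

\begin{thm}\label{T:mother}
Let $\cM$ have rank 3 and no rel, and let $X\in\cM$ be covered by one equivalence class of horizontal cylinders. Let $Y$ be a limit obtained by varying the lengths of the edges within $\cM$, so that the circumferences stay positive and the edges that vanish cut out a hyperplane $T'\subset T$. Define sealed vertices on $Y$ using $T'$. Then no cylinder of $Y$ has two sealed ends, and the horizontal cylinders on each component of $Y$ have the same size.
\end{thm}

To prove this we follow cylinder diagrams along imaginary rel deformations. Heights are concave along such deformations, and their derivatives lie in a finite set. In Section \ref{S:two} these facts determine the sizes in boundary components of rank 1. In Section \ref{S:one} we treat $Y$ by considering a counterexample whose heights change as fast as possible.

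\begin{proof}[Proof of Theorems \ref{T:main} and \ref{T:minimal} from Theorem \ref{T:mother}]
We use the facts recalled in Section \ref{S:background}. Let $\cC$ be a horizontal equivalence class. Pass to a horizontally periodic surface and collapse the other classes one at a time. This does not change the ratios of heights in $\cC$, and gives a surface $X$ covered by $\cC$.

The classes in $T$ that vanish on all edges are the multiples of the twist $\sigma$ of $\cC$. So, modulo $\sigma$, the classes that are non-negative on all edges form a pointed polyhedral cone of full dimension. For a non-zero face $F$, let $T_F\subset T$ be the span of $F$ and $\sigma$. Let $X_F$ be the limit surface whose edge lengths are given by an interior point of $F$. All circumferences on $X_F$ are positive, because their ratios are constant.

Let $C$ and $C'$ be adjacent along an edge, and choose an extreme ray $a$ on which this edge has positive length. Let $F_1$ be a face that contains $a$ as a facet. Since $T_a$ is symplectic, the intersection form on $T_{F_1}$ has a one-dimensional radical. The faces having $F_1$ as a facet together span $T$, so one of them, $F_2$, has $T_{F_2}$ symplectic. As $\dim T\geq 6$, we can continue in the same way to faces $F_2\subset F_3\subset F_4$ with $\dim T_{F_3}=5$ and $T_{F_4}$ symplectic of dimension 6.

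The boundary component through $X_{F_4}$ is prime, since every component of $X_{F_4}$ contains a cylinder of $\cC$. Hence the component $Z$ containing $C$ and $C'$ moves in an orbit closure of rank 3 with no rel, whose tangent space is $T_{F_4}$. Some edge of $Z$ vanishes on $F_3$, since otherwise Lemma \ref{L:radical} would produce rel on $Z$. So Theorem \ref{T:mother} applies, and $C$ and $C'$ have the same size on $X_{F_3}$.

The spaces $T_{F_1}$ span $T$, and hence so do the spaces $T_{F_3}$. Suppose an end is sealed on every $X_{F_3}$. The period of each of its edges is then a multiple of the circumference on every $T_{F_3}$, always with the coefficient seen on $a$. So it is this multiple on $T$, and the edge survives on every $X_{F_3}$. Repeating the argument for the circles across these edges shows that the end is sealed on $X$. Conversely, an end that is sealed on $X$ is sealed on every $X_{F_3}$.

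If $C'$ is shorter than $C$, then on every $X_{F_3}$ the cylinder $C$ is full and the far end of $C'$ is sealed. If the heights are equal and the far end of one cylinder is sealed on $X$, then on every $X_{F_3}$ the common vertex is not sealed, so the far end of the other cylinder is. In every case $C$ and $C'$ have the same size on $X$. As $X$ is connected, all sizes are equal, and Theorem \ref{T:main} follows. Two heights can occur only if $X$ has both a sealed and an unsealed vertex, which requires two points in $\Sigma$. This gives Theorem \ref{T:minimal}.
\end{proof}

\subsection{Context}
Orbit closures are linear in period coordinates \cite{EMM} and algebraic \cite{Fi}.

\bold{Cylinders.} Wright's Cylinder Deformation Theorem implies that, without rel, the ratios of heights in an equivalence class are locally constant \cite{Wcyl}. By work of Mirzakhani-Wright they lie in a finite set, which depends on $\cM$ \cite{MW}. Apisa called such orbit closures cylinder rigid and showed that this property passes to the boundary \cite{Arigid}. That observation is our starting point. Apisa-Wright classified the orbit closures in which cylinders are free or come in isometric pairs \cite{AWgeminal}. There the equality of heights is a hypothesis.

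\bold{Classification.} Higher rank orbit closures have been classified in hyperelliptic components by Apisa \cite{Ahyp}, in rank at least $\frac g2+1$ by Apisa-Wright \cite{AWhigh}, and recently in principal strata by Apisa-Jia \cite{AJ}, who also found new examples of rank 2. Apisa-Aulicino studied algebraically primitive orbit closures over quadratic fields \cite{AA}. Each of these results restricts the stratum or ties the rank to the genus.

\bold{Methods.} Cylinder degenerations, and the use of the symplectic form to find rel in the boundary, come from \cite{MW, AWhigh}. The idea of comparing two degenerations of one surface is taken from \cite{AWdiamonds}. As in \cite{LNW}, we study rank 1 orbit closures through the effect of rel on a periodic direction. Our balance law (Lemma \ref{L:balance}) is a flat-geometric reading of equations found by Benirschke-Dozier-Grushevsky \cite{BDG}.

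\section{Background}\label{S:background}

We label the points of $\Sigma$ and the components of a surface, and at a self-crossing of an orbit closure we fix a branch. For small $\xi\in T\otimes\bC$, we write $X+\xi$ for the surface whose period coordinates differ from those of $X$ by $\xi$.

\subsection{Cylinders}
The intersection form $\langle\cdot,\cdot\rangle$ is non-degenerate on $p(T)$ \cite{AEM}. The Galois conjugates of $p(T)$ over the field of definition are independent \cite{Wfield}. So if $T$ contains a rational class with non-zero image under $p$, then $T$ is defined over $\bQ$. In rank 1 the surfaces are then torus covers \cite[Section 2]{LNW}.

A cylinder $C$ has height $h_C$, circumference $c_C$ and core curve $\gamma_C$, with dual class $\gamma_C^*$. A \emph{cross curve} is a saddle connection in $C$ joining its ends. Evaluating on cross curves shows that the classes $\gamma_C^*$ of disjoint cylinders are independent. The \emph{twist} of a set $\cC$ of parallel cylinders is $\sigma_\cC=\sum_{C\in\cC}h_C\gamma_C^*$. If $\cC$ is horizontal, real multiples of $\sigma_\cC$ shear these cylinders and imaginary multiples stretch them.

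\begin{thm}[Wright \cite{Wcyl}]
The twist of an equivalence class lies in $T$.
\end{thm}

\begin{lem}\label{L:rigid}
Suppose $\cM$ has no rel. Under deformations in $\cM$ an equivalence class gains no new members, and its ratios of heights and of circumferences are constant. If $\cM$ has rank 3 and three classes are pairwise disjoint, then no other cylinder is disjoint from all of them.
\end{lem}

\begin{proof}
If $\eta=\sum_{C\in\cC}t_C\gamma_C^*\in T$, then $\langle\eta,\cdot\rangle$ is a multiple of the period of a core curve. As $T$ is symplectic, $\eta$ is unique up to scale. Comparing the twists of $\cC$ on nearby surfaces gives the first claim. A further disjoint cylinder would give a fourth class whose core curves pair trivially with the three twists. This class would be disjoint from the others, and we would have four independent isotropic vectors in $T$.
\end{proof}

\begin{thm}[Smillie-Weiss \cite{SW}]\label{T:SW}
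The closure of every horocycle orbit in a stratum contains a horizontally periodic surface.
\end{thm}

This extends to disconnected surfaces, by treating one component at a time. Horizontal cylinders keep their heights and circumferences in the limit. The theorem also implies that every subsurface with horizontal boundary contains a cylinder.

Let $\cC$ be a set of horizontal cylinders with $\sigma_\cC\in T$ that does not cover any component. For all but countably many shears of $\cC$, its closure contains no vertical saddle connection. Vertical lines then leave $\cC$ in bounded time, and we can \emph{collapse} $\cC$, that is, reduce its heights to zero without leaving the stratum. A singular point \emph{lands} on a circle if it lies on that circle after the collapse.

After the collapse, adding real multiples of $\sigma_\cC$ changes only the lengths of edges. Some length does change, and each former core curve is a path of edges with constant length. So the lengths stay positive on a bounded interval. We call the surfaces at its endpoints the \emph{two limits of the collapse}. Each edge has positive length on at least one of them.

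\subsection{The boundary}
Suppose $X_n\in\cM$ converge to a possibly disconnected finite area surface $Y$, in the sense of \cite{MW}. Let $V$ be the kernel of the collapse map on relative homology. The next statement combines \cite{MW} and \cite[Theorems 1.2 and 1.3]{CW}.

\begin{thm}[Mirzakhani-Wright, Chen-Wright]\label{T:CW}
After passing to a subsequence, $T'=T\cap\Ann(V)$ is the tangent space of an invariant subvariety $\cL$ through $Y$. This subvariety is a product of prime ones, that is, ones that are not products. A prime subvariety projects on each component to a dense open subset of an orbit closure, and the absolute periods of one component locally determine those of the others.
\end{thm}

\begin{lem}\label{L:radical}
Every $v\in T'\cap (T')^\perp$ vanishes on all closed curves of $Y$.
\end{lem}

\begin{proof}
The intersection form on $T'$ is the sum of the forms on the components of $Y$. On the absolute part of a prime factor, these are flat symplectic forms. The monodromy is Zariski dense in the symplectic group \cite{EFW}, so they are proportional, and the ratios are positive because areas are. Hence the sum is non-degenerate on $p(T')$.
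\end{proof}

We need the following form of \cite[Proposition 2.6]{MW}.

\begin{lem}\label{L:transport}
Given a path in $\cL$ starting at $Y$, there are, for large $n$, paths in $\cM$ starting at $X_n$ that converge to it, and along which a neighborhood of the part of $X_n$ being collapsed does not change.
\end{lem}

\begin{proof}
Represent a small class in $T'\otimes\bC$ by a small closed 1-form that vanishes near the singular points of $Y$. Transfer this form to $X_n$ and add it to $\omega_n$. A compact path requires finitely many such steps.
\end{proof}

The same proof works when $\cM$ is replaced by one of its boundary components. For a singular point $q$ of $Y$, let $\lambda_q\subset X_n$ be a small loop around $q$.

\begin{thm}[Benirschke-Dozier-Grushevsky]\label{T:BDG}
After passing to a subsequence, there are $m_q>0$ such that $\sum_q m_q\,\xi(\lambda_q)\lambda_q^*\in T$ for all $\xi\in T$.
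\end{thm}

This is \cite[Theorem 1.2]{BDG}, in the explicit form of \cite[Section 3]{BDG}, applied to the first level passage of a multi-scale limit of $X_n$. At a node, $m_q$ is inversely proportional to the cone angle. At other points $\xi(\lambda_q)=0$, and we set $m_q=1$.

\section{Chambers and walls}\label{S:chambers}

From now on $\cM$ has rank 3 and no rel. We call $\cL$ \emph{admissible} if it arises as above, the forms $\omega_n$ are real on $V$, and $R=(T')^\perp$ is contained in $T'$ and has dimension $k\in\{1,2\}$. By Lemma \ref{L:radical}, $R$ is the space of real rel deformations, and $\cL$ has rank $3-k$.

\subsection{Blocks}
Let $Y\in\cL$ be horizontally periodic. By Lemma \ref{L:transport}, it is a limit of surfaces $X_n$ with $\omega_n$ real on $V$. Then $\Im\omega_n\in T'$, so after a small deformation $\Im\omega_n$ equals the class $\sum h_C\gamma_C^*$ of $Y$. The cylinders of $Y$ now persist on $X_n$ as horizontal cylinders of the same heights, and they account for all the area. Thus $X_n$ is horizontally periodic, and its diagram is that of $Y$ with short edges inserted at singular points. We call $X_n$ a \emph{lift} of $Y$.

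The equivalence classes on a lift divide the cylinders of $Y$ into at most three \emph{blocks}. Their twists span the classes in $T'$ that vanish on all edges, so the blocks do not depend on the lift. By Lemmas \ref{L:rigid} and \ref{L:transport}, heights and circumferences in a block stay proportional under deformations in $\cL$. We define sealed vertices and sizes for a block using periods on $T'$.

A \emph{chamber} is a horizontally periodic surface with three blocks. The twists of the blocks span a Lagrangian subspace of $T$, which therefore contains $R$. Let $z_1,z_2,z_3$ be the periods of one core curve from each block. They are independent on $T$, and their span contains the period of every edge.

\subsection{Velocities}
An element of $R$ is the coboundary of a function on $\Sigma$. So there are \emph{velocities} $u_q\in R^*$ such that a path from $q$ to $q'$ has period $u_{q'}-u_q$ on $R$. We call this the \emph{gap} of the path. On a chamber, $u$ is constant on each vertex. The gap $d_C$ of a cylinder is the gap of an upward cross curve. It is the derivative of $h_C$ under imaginary rel, and within a block it is proportional to $h_C$.

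A priori $u$ is defined up to a constant on each component. The next lemma chooses these constants. For a vertex $w$, let $n_i(w)$ be the total circumference of the cylinders of block $i$ directly below $w$, minus that of the ones directly above.

\begin{lem}[Balance law]\label{L:balance}
There is a choice of velocities, and there are weights $\kappa_q>0$, with the following property. For every chamber there is an injective linear map $\beta=(\beta_1,\beta_2,\beta_3):R^*\to\bR^3$ such that, at every vertex $w$,
$$n_i(w)=\beta_i\Big(\sum_{q\in w}\kappa_qu_q\Big).$$
\end{lem}

\begin{proof}
Put $N\xi=\sum m_q\xi(\lambda_q)\lambda_q^*$. This class lies in $T$, vanishes on $V$, and is a coboundary on $Y$, so it lies in $R$. The periods $\lambda_q$ vanish on $T'$. They span $(T/T')^*$, because every $v\in R$ is a combination of the $\lambda_q^*$, and $v\mapsto\langle v,\cdot\rangle$ identifies $R$ with $(T/T')^*$. Since $|\langle N\xi,\xi\rangle|=\sum m_q\xi(\lambda_q)^2$, the map $N:T/T'\to R$ is an isomorphism.

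Use $N$ to identify $R^*$ with $(T/T')^*$. Up to a common sign we may take $u_q=m_q\lambda_q$, and we set $\kappa_q=1/m_q$. These data are carried along paths in $\cL$ by Lemma \ref{L:transport}. On a lift of a chamber, $\sum_{q\in w}\lambda_q$ is homologous to the signed sum of the core curves next to $w$. If each $z_i$ is scaled to have value 1 on the chamber, its period is $\pm\sum n_i(w)z_i$. So we let $\beta$ be the expansion in the $z_i$, with the appropriate sign.
\end{proof}

Summing over vertices gives $\sum\kappa_qu_q=0$. Also, $\sum_w n_i(w)u_w=\sum c_Cd_C$, where the second sum is over block $i$. So $\beta_i\neq0$ whenever block $i$ has non-zero gaps.

\subsection{Wall crossing}
A small imaginary rel deformation $Y+it$ of a horizontally periodic surface is horizontally periodic. Indeed, near the vertices of $Y$ the new imaginary part is the differential of a function, with value $u_q(t)$ at $q$. The cylinders of $Y$ persist, and the level sets of this function form new \emph{thin} cylinders.

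Let $\cE$ be a block of a chamber, with non-zero gaps. Collapsing $\cE$ after a generic shear gives a \emph{wall}. Continuing slightly in the direction $-i\sigma_\cE$ gives a new chamber, in which $\cE$ is replaced by a thin block $\cE'$ whose gaps point the opposite way.

On the wall, the velocities on each circle span a segment parallel to the gaps of $\cE$. For a surviving cylinder $C$, the sum of the lengths of the segments of its two ends is its \emph{slide}. Crossing the wall adds to $d_C$ a vector in the direction of the gaps of $\cE$, whose length is the slide. Hence the slides in a block are proportional to the heights. At least one block slides. We will often use two observations.
\begin{enumerate}
\item[(W1)] If $C$ is adjacent to $E\in\cE$, then for a suitable shear a point on the far end of $E$ lands on $C$. If a block is not adjacent to $\cE$, it does not slide.
\item[(W2)] Let $q$ lie on a circle of the wall. The distance from $u_q$ to one endpoint of the segment of that circle is a sum of gaps of $\cE$, and the distance to the other is a sum of gaps of $\cE'$.
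\end{enumerate}
To see (W2), join $q$ to the surviving cylinder by a vertical segment, on either side of the wall.

\begin{lem}\label{L:exist}
Every $Y\in\cL$ can be deformed to a chamber so that its horizontal cylinders persist, and end up horizontal with the same circumferences. If $k=1$ and $u$ is constant on each end of the cylinders of a horizontal block, we can arrange that the gaps of this block do not decrease in absolute value.
\end{lem}

\begin{proof}
We follow \cite[Section 8]{Wcyl}. By Theorem \ref{T:SW} we can reach a horizontally periodic surface. In the limit the ends of the given block may acquire new points. A small imaginary rel deformation, in the direction that shrinks the block, makes $u$ constant on its ends again, with gaps at least as large as before.

Among the surfaces so obtained, choose one with the most horizontal cylinders. Suppose $\xi\in T'$ vanishes on all core curves but not on all edges. After adding a small multiple of $i\xi$, the cylinders no longer cover the surface, and repeating the construction gives more cylinders. So there is no such $\xi$. The periods of the core curves span a space of dimension at most $3-k$, and $\dim T'=6-k$. Hence there are three blocks.
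\end{proof}

\section{Boundary components of rank 1}\label{S:two}

In this section $k=2$. On a chamber, $R$ consists of the combinations of twists that preserve area. So the gaps of the three blocks are pairwise independent and positively span the plane $R^*$. By Lemma \ref{L:radical}, rel also preserves the area of each component $Z$. Therefore $Z$ contains the same fraction of the area of each block.

Write $\hat d_C=d_C$ if $C$ is full and $\hat d_C=2d_C$ if $C$ is a half cylinder.

\begin{prop}\label{P:two}
For every chamber there are vectors $g_1,g_2,g_3$ and scales $a_Z>0$ such that $\hat d_C=a_Zg_i$ for every cylinder $C$ of block $i$ on the component $Z$. Moreover, one of the following holds.
\begin{enumerate}
\item[(A)] $g_1+g_2+g_3=0$, any two blocks are adjacent, and no vertex is sealed.
\item[(C)] In suitable coordinates the non-zero velocities on $Z$ are exactly $(\pm a_Z,0)$ and $(0,\pm a_Z)$. Only blocks with $g_i=(\pm2,0)$ or $(0,\pm2)$ have sealed vertices. Wall crossings lead to a chamber in which one block has all its ends on the first axis and another has all its ends on the second.
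\end{enumerate}
\end{prop}

\subsection{Corners}
Call the blocks $\cD,\cE,\cJ$. Collapsing both $\cE$ and $\cJ$ gives a \emph{corner} $Y_0$, covered by $\cD$. For small $t\in R$, the surface $Y_0+it$ is a chamber unless $t$ annihilates the non-zero gap of some edge. Its blocks are $\cD$ and two thin blocks, whose heights are linear in $t$. So a neighborhood of $0$ in $R$ is divided into sectors, and one thin block dies on each bounding ray of a sector. In particular, a thin block lives in exactly two consecutive sectors, and every non-zero gap of an edge of $Y_0$ is parallel to the gaps of some thin block.

For $D\in\cD$, let $P_D^+$ and $P_D^-$ be the convex hulls of the velocities on its top and bottom circles. The height of $D$ on $Y_0+it$ is $h_D$ plus the minimum of $t$ on $P_D^+-P_D^-$. The heights stay proportional, and they decrease for $t\neq0$, since thin cylinders appear. Hence there is a polygon $\Pi$ with
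\begin{equation}\label{E:Pi}
P_D^+-P_D^-=h_D\Pi \quad\text{for all } D\in\cD, \qquad 0\in\operatorname{int}\Pi.
\end{equation}

\begin{lem}\label{L:sink}
On every wall there is a cylinder all of whose top edges have non-zero gap.
\end{lem}

\begin{proof}
Otherwise there is a closed curve $\delta$ that always moves upward and crosses only edges of gap zero. Let $\cE$ be the collapsed block. Lift the wall to $\cM$, with generic real periods, and consider the two limits of the collapse there. The edges that vanish at each limit have proportional periods. Let $\ell_0$ and $\ell_1$ be positive multiples of these periods, with $\ell_0(\sigma_\cE)=1=-\ell_1(\sigma_\cE)$, and write $\ell_i=\langle v_i,\cdot\rangle$. The edges crossed by $\delta$ have constant length, so $\delta$ survives on both limits. Lemma \ref{L:radical} gives $v_0(\delta)=v_1(\delta)=0$.

The functional $\ell_0+\ell_1$ vanishes on the three twists. So $v_0+v_1$ lies in their span, which is $\bR\Im\omega\oplus R$, where $\omega$ is the form on the wall. Since $\ell_0+\ell_1$ is positive on $\Re\omega$, the coefficient of $\Im\omega$ is not zero. Thus $\int_\delta\Im\omega=0$, which is absurd.
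\end{proof}

Consider a wall at which $\cE$ is replaced by $\cE'$. Measure slides in units of the shortest gap of $\cE$. Let $r$ be the shortest gap of $\cE'$, and let $k_\cD$ and $k_\cJ$ be the slides of the shortest cylinders of $\cD$ and $\cJ$. By (W2), each is either zero or at least $\max(1,r)$.

Choose coordinates $(x,y)$ on $R^*$ in which the gaps of $\cJ$ and $\cE$ point along the positive $x$-axis and $y$-axis. A corner is \emph{split} if on each of its vertices either $x$ or $y$ is constant.

\begin{lem}\label{L:onebend}
Suppose $k_\cJ=0$, and collapse $\cJ$ to get a corner. If the corner is not split, then $k_\cD>1+r$.
\end{lem}

\begin{proof}
On the wall, $x$ is constant on each vertex and $u$ is constant on each circle of $\cJ$. So when $\cJ$ is collapsed, points land only on edges of gap zero, and they have the same $y$-coordinate as those edges. Hence every non-zero gap of an edge of the corner is parallel to an axis, and we may speak of $x$-edges and $y$-edges. The velocities on a top circle trace out a comb, with one spine containing all the $y$-edges and with teeth pointing to the right. On a bottom circle the teeth point to the left. Call a circle \emph{mixed} if it has edges of both kinds.

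Step 1: We may assume that some circle is mixed. If none is, then by \eqref{E:Pi} each circle has edges of exactly one kind. The sectors are then the four quadrants, and no thin block slides. As the corner is not split, some edge of gap zero lies between circles of different kinds. On one of the two walls $t_y=0$, this edge borders a thin cylinder on one side and a circle with $y$-edges on the other. Both walls have the same $k_\cD$ and $r$. Replace our wall by this one, and use (W1) to make a point land on the edge.

Step 2: The right side of $\Pi$ contains a segment parallel to the $y$-axis. Indeed, the top circle given by Lemma \ref{L:sink} is a spine without teeth.

Step 3: Only one velocity $u_*$ has maximal $x$-coordinate. By \eqref{E:Pi}, no $P_D^+$ is contained in the line $x=x_{\max}$. So a vertex of the wall with $x=x_{\max}$ has only cylinders of $\cJ$ below it. It therefore has constant $u$, and on the chamber it does not meet $\cE$. By Lemma \ref{L:balance}, its velocity lies on the line $\beta_\cE=0$. This line passes through the origin and $x_{\max}>0$, so the claim follows.

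Step 4: The segment of Step 2 reaches neither the bottom nor the top of $\Pi$. Suppose it reaches the bottom; the other case is symmetric. Then each $P_D^+$ contains the lower right corner of its bounding rectangle. So every $P_D^+$ that contains $u_*$ lies above and to the left of $u_*$.

For $t$ near $(-1,0)$, take a thin cylinder directly above a point of velocity $u_*$. Its core curve follows top circles that contain $u_*$. So it persists as long as $u_*$ is the strict minimum of $t$ on these circles, which includes the quadrant $t_x<0<t_y$. The ray through $(-1,0)$ bounds a sector, because there are $y$-edges. Since a thin block lives in only two sectors, this quadrant is a single sector.

It follows that $\cE$ does not slide when $\cJ$ dies on the ray through $(0,1)$. The description by combs then also holds with $x$ and $y$ exchanged. So each $P_D^+$ and each $-P_D^-$ is a possibly degenerate right triangle, with its right angle at the lower left. By Step 3, a bottom circle through $u_*$ has constant $y$. For its cylinder, \eqref{E:Pi} and Step 2 force $P_D^+$ to be a segment parallel to the $y$-axis. So $\Pi$ is a rectangle, and all the triangles are degenerate. This contradicts Step 1.

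Step 5: The slide of $D$ is the sum of the $y$-ranges of $P_D^+$ and $P_D^-$. By Steps 2 and 4, the right boundary of $\Pi$ has three consecutive parts of positive $y$-range. So either one of the two circles has two intermediate values of $y$, or one has an intermediate value and the other has positive range. In both cases (W2) shows that the slide exceeds $1+r$.
\end{proof}

\subsection{Proof of Proposition \ref{P:two}}
Consider all the chambers that can be reached from the given one by shearing and stretching blocks and crossing walls.

\bold{Case 1: No wall leads to a split corner.}
By Lemma \ref{L:onebend}, every wall satisfies
\begin{equation}\label{E:concave}
k_\cD+k_\cJ\geq 1+r, \quad\text{with equality only if } k_\cD=k_\cJ=r=1.
\end{equation}
On a chamber, let $h_1,h_2,h_3$ be the heights of the shortest cylinders of the three blocks. Regard them as affine functions of the imaginary rel parameter $t\in R$, and put $S=h_1+h_2+h_3$.

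Start at any wall and move in both directions along a generic line in $R$, shearing each block generically before it dies. Only countably many height functions can occur, so two blocks never die at once. By \eqref{E:concave}, the positive function $S$ is concave along the line. Its slope takes finitely many values, because there are finitely many velocities. So equality holds in \eqref{E:concave} at all but finitely many of the walls we cross.

At a wall with equality, $(h_1,h_2,h_3)$ is replaced by $(-h_1,h_2+h_1,h_3+h_1)$, up to order. So in each direction the height functions eventually stay in one lattice in the space of affine functions on $R$. On a bounded interval of time they also stay in a bounded set, so only finitely many walls are crossed. Thus $S$ is defined on the whole line, and is therefore constant. Hence equality holds in \eqref{E:concave} at every wall, and the gaps $g_i$ of the shortest cylinders sum to zero.

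Write $d_C=a_Cg_i$. At each wall the slide of $C$ equals $a_C$. By (W1), adjacent cylinders $C$ and $E$ of different blocks satisfy $a_E\leq a_C$, and so $a_E=a_C$ by symmetry. Suppose two cylinders of one block are adjacent. For a suitable shear, a point passes through both and lands on some $C$. The last cylinder $E$ that it passes through is adjacent to $C$, so the slide of $C$ exceeds $a_E=a_C$, which is impossible. Hence no vertex is sealed and $a_C$ is constant on components. This proves (A).

\bold{Case 2: Some corner is split.}
On each vertex of the corner, Lemma \ref{L:balance} gives $\sum\kappa_qu_q=0$. So all velocities lie on the two axes. In a chamber $P$ next to the corner, $\cJ$ has its ends on the $x$-axis and $\cE$ has its ends on the $y$-axis. By \eqref{E:Pi}, no vertex of the corner has constant $u$ and each component has vertices of both kinds, so each component has velocities on all four half axes.

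Take any chamber, and a block $i$ whose gaps are not parallel to an axis. Group the vertices according to the components of the union of this block and the edges. By Lemma \ref{L:balance}, each group has its weighted barycenter on the line $\beta_i=0$. A group that contains a cylinder has exactly two velocities, one on each axis, so this line is not an axis. Every other group therefore has velocity zero. So the direction of the gaps matches the non-zero velocities on one axis with those on the other, and its slope is $\pm\max|y|/\max|x|$. Rescale so that this is $\pm1$. Now all gaps of blocks are parallel to an axis or a diagonal.

On $P$, each $D\in\cD$ has one end on each axis, at the same distance $a_D$ from the origin. Suppose $q$ lands on $D$ when $\cE$ is collapsed. We claim that $|u_q|$ is $0$ or $a_D$. Shear $\cD$ until $q$ is almost aligned with a point $q'$ on the other end of $D$, and collapse $\cD$. On the resulting corner, $q$ and $q'$ are joined by very short edges. The gradient of the length of an edge under real rel is its gap, and the shear of $\cE$ was generic, so these edges have parallel gaps. Hence $u_q-u_{q'}$ is parallel to an axis or a diagonal, which proves the claim.

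Points on top of a cylinder of $\cE$ land on circles with $y=-a_D$, and points on the bottom land on circles with $y=a_D$. By the claim, each $E\in\cE$ has $y\geq0$ on top and $y\leq0$ on the bottom. If both are non-zero, then $E$ is adjacent only to $\cD$, and its ends are at $\pm a_D$. If two cylinders of $\cE$ are adjacent, they meet at $y=0$. Shearing so that a point passes through both shows that their other ends are at the same distance from the origin. The same holds for $\cJ$, which shares no vertex with $\cE$. By connectedness, the non-zero velocities on $Z$ have a common norm $a_Z$.

We return to the given chamber. A sealed vertex has $u=0$ by Lemma \ref{L:balance}, and a vertex that meets only one block is sealed, since $\cL$ has rank 1. Diagonal blocks thus have the required form. Consider a block with gaps along the $x$-axis. If all its ends at the origin are sealed, we take $g_i=(\pm2,0)$. Otherwise one such end is adjacent to another block, whose gaps must lie along the $y$-axis. By (W1), we can cross the wall of that block so that our block becomes diagonal. This does not change $x$-coordinates. So every cylinder of our block had gap $(\pm a_Z,0)$ and slid at an end at the origin. None of these ends is sealed, and we take $g_i=(\pm1,0)$. This proves (C). \qed

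\section{Proof of Theorem \ref{T:mother}}\label{S:one}

In this section $\cL$ is admissible with $k=1$, so gaps are real numbers. The \emph{speed} $s(C)$ of a cylinder is $|d_C|$ if $C$ is full and $2|d_C|$ if $C$ is a half cylinder. Within a block, speed is proportional to size. A block is \emph{good} if on each component its cylinders have equal sizes, and \emph{bad} otherwise. This does not change as long as the block persists.

\begin{prop}\label{P:one}
In any chamber, every block with non-zero gaps is good.
\end{prop}

\subsection{Chambers with a block of gap zero}

\begin{lem}\label{L:zero}
If one block of a chamber has gap zero, then the other two are good.
\end{lem}

\begin{proof}
Let $\cD$ have gap zero. Then $R$ is spanned by a combination of $\sigma_\cE$ and $\sigma_\cJ$, so $\cE$ and $\cJ$ stay parallel in $\cL$. Perturb to a surface $Y$ on which $\cD$ is horizontal and parallel saddle connections have proportional periods. Collapse $\cD$, and let $Y_0$ and $Y_1$ be the two limits.

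The heights in $\cD$ stay proportional, so the periods of its cross curves and boundary edges span a space of dimension two, which annihilates $R$. The edges that vanish on $Y_i$ span a line in this space. Hence $Y_i$ lies in an admissible component with $k=2$.

The blocks $\cE$ and $\cJ$ are transverse to $\cD$, so the collapse does not affect neighborhoods of the interiors of their boundary saddle connections. They therefore have the same sealed ends on $Y$ and on $Y_i$. Divide the size of each of their cylinders by the largest size in its block. By Lemma \ref{L:exist} and Proposition \ref{P:two}, the result is constant on each component of $Y_i$.

Call the components of the complement of $\overline{\cD}$ in $Y$ pieces. Each piece contains a cylinder by Theorem \ref{T:SW}, and so contains a cylinder of $\cE\cup\cJ$ by Lemma \ref{L:rigid}. Two pieces that share an edge after the collapse lie in the same component of $Y_0$ or of $Y_1$. The lemma follows.
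\end{proof}

\subsection{Varying the circumferences}
Let $Q$ be a chamber with no block of gap zero. Pairing with $R$ shows that, on $T'$, the only relation among the periods $z_i$ comes from $\sum d_C\gamma_C=0$. So the gaps of one block have the opposite sign to those of the other two. We call this block \emph{long} and the others \emph{short}. If $\cE$ is long, we rescale so that
$$z_\cE=z_\cD+z_\cJ.$$
The values of $(z_\cD,z_\cJ)$ for which all edges have positive length form a cone in the positive quadrant. We call $Q$ \emph{pure} if this cone is the whole quadrant. In that case every edge on a short block has period proportional to the circumference of that block.

If $Q$ is not pure, the cone has a boundary ray inside the quadrant. Moving to this ray gives an \emph{interior limit} of $Q$. It is a chamber in an admissible component with $k=2$, so it has type (A) or (C). Any finite sequence of its wall crossings can also be performed in $\cL$, on nearby chambers. Gaps in $\cL$ are obtained from gaps in the limit by evaluating on a generator $v$ of $R$.

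\begin{lem}\label{L:v}
For an interior limit of type (C), the vector $v$ annihilates an axis or a diagonal, and $\cL$ has a chamber with a block of gap zero.
\end{lem}

\begin{proof}
Pass to the chamber described in (C), and to a nearby chamber of $\cL$. We may assume that the latter has no block of gap zero. By Lemma \ref{L:balance} for $\cL$, a vertex of maximal velocity meets all three blocks. On a component $Z$ of the limit, velocity in $\cL$ equals $u_q(v)$ plus a constant. So the maximum of $u_q(v)$ is attained on the $x$-axis for one component, and on the $y$-axis for another. Hence $|v_x|=|v_y|$. Crossing the wall of an axial block moves the third block to the other diagonal, so its gap becomes zero.
\end{proof}

Suppose instead that $z_\cJ=0$ is a boundary ray. Let the circumferences and heights of $\cJ$ tend to zero. The limit $Q^\flat$ is covered by $\cD$ and $\cE$, and lies in a boundary component of rank 1 and dimension 3. We normalize $z_\cD=z_\cE=1$ on $Q^\flat$. The edges of $Q^\flat$ divide the neighborhood of each singular point into upper and lower half discs. On $Q$, each half disc corresponds to a possibly empty chain of edges, of total period $wz_\cJ$. We call this chain a \emph{window} of \emph{width} $w$.

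By Lemma \ref{L:transport}, we can deform $Q^\flat$ while leaving $\cJ$ and the windows unchanged, provided they are tiny. Suppose we arrive at a horizontally periodic surface whose edges have gap zero. As in the construction of lifts, the corresponding surface of $\cL$ may be taken to be a chamber. In it $\cJ$ has the same gaps as before, and is short because it is tiny.

In particular, rotating $Q^\flat$ through the angle $n\pi$ gives chambers $Q_n$, which we call the \emph{rotations of $Q$ around $\cJ$}. The long block of $Q_n$ is $\cE$ for even $n$ and $\cD$ for odd $n$. From $Q_n$ to $Q_{n+1}$, each window moves to the next half disc. So one window passes across each endpoint of an edge of $Q^\flat$, and these two windows come from opposite sides of the edge. Each changes the period of the edge by $\pm wz_\cJ$.

\begin{lem}\label{L:clean}
Suppose all the $Q_n$ are pure. Then each vertex of $Q^\flat$ is of one of two kinds.
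\begin{enumerate}
\item Its windows are empty, and it is a sealed vertex of $Q$.
\item It has only $\cE$ on one side and only $\cD$ on the other. Its edges have a common length $\ell$. The windows facing $\cE$ have width $\ell$, and the others are empty.
\end{enumerate}
Up to one common factor, the speed of a cylinder in $\cD\cup\cE$ is the mean of $\ell$ over its unsealed ends.
\end{lem}

\begin{proof}
By purity, a non-empty window always faces the long block. So if an upper window at $q$ is non-empty, then all upper half discs at $q$ lie in $\cE$ and all lower ones lie in $\cD$. The same holds with upper and lower exchanged.

Take an edge of length $\ell$ with, say, $\cE$ below it and $\cD$ above it. The upper windows at its endpoints are empty. Its period on $Q_n$ is $\ell z_\cD$ for even $n$ and $\ell z_\cE$ for odd $n$, so it changes by $\pm\ell z_\cJ$ at every step. Hence all lower windows at both endpoints have width $\ell$. This spreads over the vertex and gives (2). A vertex with no edge between $\cD$ and $\cE$ meets only one block. That block is short for one parity of $n$, so purity gives (1).

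Define $f=\ell$ on vertices with $\cE$ below, $f=-\ell$ on vertices with $\cE$ above, and $f=0$ on sealed vertices. Choose $\xi\in T'$ with $z_\cD(\xi)=0$ and $z_\cJ(\xi)=1$. On $Q_0$ and $Q_2$, the deformation $i\xi$ keeps the boundary of $\cD$ horizontal. So on both surfaces the values of $\xi$ on cross curves of $\cD$ are proportional to the heights. Between $Q_0$ and $Q_2$ these values change by $\pm(f(\text{top})-f(\text{bottom}))$. Thus this difference is proportional to the gap on $\cD$. Using $Q_1$ and $Q_3$ gives the same for $\cE$. The two factors agree, because the changes in both $f$ and $u$ sum to zero along a closed upward curve.
\end{proof}

\subsection{A fastest bad block}
Suppose Proposition \ref{P:one} fails. The largest speed in a block takes finitely many values. Let $\mu>0$ be its maximum over all bad blocks of all chambers, and call a bad block \emph{fastest} if it attains $\mu$.

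\begin{lem}\label{L:pure}
A chamber in which a fastest block is short is pure.
\end{lem}

\begin{proof}
Let $\cJ$ be the fastest block and $\cD$ the other short block. They are not adjacent, since otherwise (W1) would increase the speeds of $\cJ$. So an interior limit must have type (C). The gaps of its blocks occupy three of the four possible directions, and by Lemma \ref{L:v} the fourth is annihilated by $v$. Cross the wall of $\cD$. The block $\cJ$ does not slide, so $\cE$ does, and it moves to the fourth direction. Now $\cE$ has gap zero in $\cL$, so $\cJ$ is good by Lemma \ref{L:zero}, a contradiction.
\end{proof}

\begin{lem}\label{L:short}
There is a chamber in which a fastest block is short.
\end{lem}

\begin{proof}
Let $\cJ$ be a fastest block of $Q$. By Lemma \ref{L:zero}, no block of $Q$ has gap zero. Suppose $\cJ$ is long. If the cone of $Q$ reaches an axis, one rotation makes $\cJ$ short. So suppose $Q$ has two interior limits. Every edge survives on one of them. If both have type (A), then the height of a cylinder divided by the largest height in its block is the same for adjacent cylinders, and no vertex is sealed. So $\cJ$ is good, which is false.

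Hence one limit has type (C). By Lemmas \ref{L:v} and \ref{L:zero}, some block is good. On a component that it meets, its twist is proportional to a rational class, so the orbit closure of this component is defined over $\bQ$. We can therefore perturb $Q$ so that $\cJ$ stays horizontal, the other blocks are slightly tilted, and the imaginary absolute periods of this component are rational. The component is then horizontally periodic.

The component also contains a tilted cylinder. Indeed, the components of the interior limits meet all three blocks. A horizontal cylinder that crosses a slightly tilted one has very large circumference. Lemma \ref{L:exist} gives a chamber containing this cylinder, in which $\cJ$ is still fastest. No block has gap zero, by Lemma \ref{L:zero}. Since $\sum c_Cd_C=0$ and there are finitely many possible gaps, $\cJ$ is not long.
\end{proof}

\begin{lem}\label{L:const}
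Suppose a fastest block $\cJ$ is short in $Q$. Then Lemma \ref{L:clean} applies, and $\ell$ is constant on each component of $Q^\flat$.
\end{lem}

\begin{proof}
By Lemma \ref{L:pure}, Lemma \ref{L:clean} applies to $Q^\flat$ and to all its horizontally periodic deformations whose edges have gap zero. The windows do not change. So the function $f$ on singular points, defined in the proof of Lemma \ref{L:clean}, changes only by a common factor. We keep the values of $f$ and $\ell=|f|$ from $Q^\flat$. Let $b(C)$ be the mean of $\ell$ over the unsealed ends of $C$.

Cross the wall of one of the two blocks of $Q^\flat$. The gaps of the surviving block change sign. Each of its unsealed ends moves to points where $f$ has the opposite sign. All points with $f\neq0$ that land on one end have the same value of $f$, since no cylinder has two ends of the same sign. On both sides of the wall, each point with $f\neq0$ appears on the surviving block once for each $2\pi$ of its cone angle, and the edge lengths are proportional to $\ell$. Circumferences do not change, so neither does $\sum c_C|d_C|$ over this block. Hence $b(C)$ is unchanged for each surviving $C$.

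A point with $f\neq 0$ that lands on $C$ passes through one full cylinder or two half cylinders. Call the mean of $b$ over these cylinders the \emph{value} of the landing. We have shown that $b(C)$ is the mean of the values of landings on its unsealed ends.

Let $b_0$ be the minimum of $b$ on a component $Z$. We check that the property $b=b_0$ passes to adjacent cylinders.
\begin{enumerate}
\item Suppose a half cylinder $C$ is adjacent to $C'$ at its unsealed end. If $C'$ is a half cylinder, then $b(C')=b(C)$. If $C'$ is full, a point on its far end lands on $C$ by (W1). So both ends of $C'$ have $\ell=b(C)$.
\item Suppose $b(C)=b_0$. Then every landing on $C$ has value $b_0$. By (W1), every full cylinder adjacent to $C$ has $b=b_0$.
\item Suppose $C$ and $C'$ are adjacent at a sealed vertex and $b(C)=b_0$. For a suitable shear, a point passes through $C'$ and $C$ and lands on a cylinder adjacent to $C$. That cylinder has $b=b_0$ by (1), and so $b(C')=b_0$ by (2).
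\end{enumerate}
So $b$ is constant on $Z$. If $Z$ has a half cylinder, then (1) shows that $\ell$ is constant.

Otherwise $Z$ has just two velocities, with values $\ell_1\leq\ell_2$ of $\ell$, and its cylinders in each block have a common height, $h_\cD$ or $h_\cE$. So $Z$ is a torus cover. Shear the two blocks so that a vertical saddle connection crosses exactly two cylinders and joins points with $\ell=\ell_2$. Its gap is zero, so its direction is periodic on $Z$. After a small rel deformation, all vertical saddle connections on $Z$ have gap zero.

Rotate this direction to the horizontal. Use Theorem \ref{T:SW} and a small rel deformation to make the other components periodic with edges of gap zero; this does not change the edge lengths on $Z$. By Lemma \ref{L:clean}, the saddle connections in this direction at the points with $\ell=\ell_1$ have length $(\ell_1/\ell_2)(h_\cD+h_\cE)$. But each of them crosses at least two of the original cylinders. Hence $\ell_1=\ell_2$.
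\end{proof}

\begin{proof}[Proof of Proposition \ref{P:one}]
By Lemma \ref{L:short}, there is a chamber $Q$ with a short fastest block $\cJ$. Let $\cE$ be its long block. By Lemma \ref{L:const}, adjacent cylinders of $\cD$ and $\cE$ have equal speeds. More generally, speed is constant on each component of $Q^\flat$, and such a component contains the same fraction of the areas of $\cD$ and $\cE$. Up to a common factor, each unsealed end of $E\in\cE$ alternates between windows of period $s(E)z_\cJ$ and edges of period $s(E)z_\cD$ that border $\cD$. After replacing $Q$ by $Q_1$ if necessary, we may assume that if $\cE$ has a sealed vertex then so does $\cD$.

Since $Q$ is pure, we can also form its rotations $Q_n'$ around $\cD$. For even $n$ the block $\cJ$ is short, so $Q_n'$ is pure and has the structure just described.

\bold{Case 1: All the $Q_n'$ are pure.}
Apply Lemma \ref{L:clean} with $\cD$ and $\cJ$ exchanged. It shows that each of the windows above is a single edge, and that $s(J)$, for $J\in\cJ$, is the mean of the speeds of the cylinders of $\cE$ at its unsealed ends. So if $\cD$ is good, then $\cJ$ is good. Otherwise $\cD$ is a fastest block. Lemma \ref{L:const} then applies to $\cD$ as well, so all adjacent cylinders of $Q$ have equal speeds. Again $\cJ$ is good, a contradiction.

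\bold{Case 2: For some odd $n$, the chamber $Q_n'$ has an interior limit $P$.}

Step 1: Edges on $\cJ$. Consider an edge of $J\in\cJ$ on $Q_{n-1}'$. Its period is proportional to $z_\cJ$, and the windows facing $J$ are empty. Either its period on $Q_n'$ is the same, or a non-empty window passes to $J$ from the cylinder $E$ on the other side. In the second case $E\in\cE$, and the window borders some $D\in\cD$ with $s(D)=s(E)$. On $Q_n'$ the cylinders $J$ and $D$ are then adjacent along an edge that survives on $P$. Every non-empty window facing $J$ on $Q_n'$ arises in this way.

Thus, on $Q_n'$, a circle of $\cJ$ that is not adjacent to $\cD$ has only edges with periods proportional to $z_\cJ$. All edges on $\cD$ have periods proportional to $z_\cD$. So $\cD$ and $\cJ$ have the same sealed ends on $Q_n'$ and on $P$.

Step 2: Speeds. By Proposition \ref{P:two}, on each component $Z$ of $P$ we have $s(D)=\alpha a_Z$ and $s(J)=\alpha' a_Z$, with constants $\alpha$ and $\alpha'$. As $\cJ$ is bad, so is $\cD$. By Lemma \ref{L:pure}, $\cD$ is not fastest, so $\alpha<\alpha'$. We claim that $\alpha'=2\alpha$, that $\cD$ and $\cE$ have no sealed vertex, and that $s(E)=\alpha a_Z$ for $E\in\cE$ on $Z$.

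In type (A), this holds because $\cD$ and $\cE$ have the same largest speed and $g_1+g_2+g_3=0$. In type (C), use Lemma \ref{L:v} to scale $v$ so that its coordinates lie in $\{0,\pm1\}$. Then $\alpha,\alpha'\in\{1,2\}$, so $\alpha=1$ and $\alpha'=2$. Hence $\cD$ has no sealed vertex, and by our choice of $Q$ neither does $\cE$. We have $s(E)\geq a_Z$, and the area-weighted mean speeds of $\cD$ and $\cE$ agree. So equality holds.

Define $s'=s$ on $\cD\cup\cE$ and $s'=s/2$ on $\cJ$. We have shown that $s'$ agrees on the two sides of each edge that survives on $P$. By Step 1, it also agrees on the two sides of each edge on $\cJ$. It remains to treat edges between two cylinders of $\cE$, and these are also edges of $Q$.

Step 3: Edges inside $\cE$. On $Q$, let $E'\in\cE$ lie directly above $E\in\cE$, and choose a generic point $o$ on a common edge. By purity we may take $z_\cD>z_\cJ$. Choose a window on top of $E'$, and consider the two shears of $\cE$ that bring its endpoints vertically above $o$. Window lengths are proportional to heights. So the two corresponding points below $o$, on the bottom of $E$, are exactly one window length apart. One of them lies on an edge bordering some $D\in\cD$, and $s(D)=s(E)$.

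Cross the wall of $\cE$ at that shear. The top of $D$ slides by at least $s(E)+s(E')$. The bottom of $D$ slides by at least $s(E)$, because its edges are at least as long as any edge on the far end of an adjacent cylinder. So the speed of $D$ becomes at least $s(E)+s(E')$. The block $\cD$ is bad and its largest speed was $\mu/2$, so its speeds can at most double. Hence $s(E')\leq s(E)$, and by symmetry they are equal.

Thus $s'$ is constant on components and $\cJ$ is good. This contradiction proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:mother}]
The hyperplane $T'$ contains $(T')^\perp$, so $Y$ lies in an admissible component with $k=1$. It is covered by one block $\cC$. A generator $v$ of $R$ preserves area, so it is not a multiple of $\sigma_\cC$, and some edge has non-zero gap. So both of the deformations $Y\pm i\varepsilon v$ create thin cylinders and reduce all the heights in $\cC$. The height of a cylinder with two sealed ends would be linear in $\varepsilon$, so there is no such cylinder.

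On $Y+i\varepsilon v$, the velocity is constant on each end of $\cC$ and the gaps are non-zero. By Lemma \ref{L:exist}, $\cC$ continues to a block with non-zero gaps in a chamber. It is good by Proposition \ref{P:one}.
\end{proof}

\end{document}
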